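\documentclass[12pt,twoside]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\title{Termination of flips and Shokurov's index conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\mld}{\operatorname{mld}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\wt}{\operatorname{wt}}
\newcommand{\divi}{\operatorname{div}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\Aff}{\mathbb{A}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{cl}[thm]{Claim}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{note}[thm]{Notation}

\begin{document}

\begin{abstract}
We show that an infinite sequence of log canonical flips with real boundary would force the minimal log discrepancies of klt singularities of some fixed dimension, with no boundary, to be dense in an interval. We also show that Shokurov's index conjecture for such singularities implies termination of flips in all dimensions.
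\end{abstract}

\maketitle

\section{Introduction}\label{sec-intro}

All varieties are defined over $\CC$. Our terminology is that of \cite{KM}, except that we use log discrepancies. The subject of this paper is the following conjecture.

\begin{conj}[Termination conjecture]\label{conj-term}
There is no infinite sequence of flips starting from a projective log canonical pair $(X,\Delta)$, where $\Delta$ is an effective $\RR$-divisor.
\end{conj}

Gongyo \cite{G} reduced the non-vanishing conjecture for log canonical pairs with real boundary to the case of klt pairs with rational boundary, assuming two ACC conjectures and abundance in lower dimensions. Proofs of non-vanishing and abundance have since been announced \cite{O}, and Hashizume \cite{H} has proved termination for klt pairs with big boundary. Conjecture \ref{conj-term} remains open. The general approach to it is due to Shokurov \cite{S}, who derived it from two conjectures on minimal log discrepancies. One of them, lower semicontinuity, is the subject of a recent theorem of Landi \cite{L}. The other is the following.

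\begin{conj}[ACC conjecture, \cite{S}]\label{conj-acc}
The minimal log discrepancies of log canonical pairs of fixed dimension, with coefficients in a fixed DCC set of real numbers, satisfy the ACC.
\end{conj}

Shokurov also predicted that the minimal log discrepancy bounds the Cartier index. This fails for singularities which are not klt \cite{NS}. We need it only for klt singularities without boundary.

\begin{conj}[Index conjecture, cf.~\cite{K}, \cite{NS}]\label{conj-index}
For $d\in\ZZ_{>0}$ and $a\in\QQ_{>0}$ there is $I\in\ZZ_{>0}$ such that $IK_X$ is Cartier at $x$ whenever $X$ is a klt variety of dimension $d$ and $x$ is a closed point with $\mld(x;X)=a$.
\end{conj}

Conjecture \ref{conj-index} concerns one value $a$ at a time, and on its face it says nothing about increasing sequences of such values. Put
$$
\mathcal{M}_d=\{\mld(x;X)\mid X \text{ is a klt variety of dimension } d,\ x\in X \text{ is a closed point}\}.
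$$
Our main theorem replaces Conjecture \ref{conj-acc} by a much weaker statement, in which no boundary appears.

\begin{thm}\label{main}
Assume that $\mathcal{M}_d$ is nowhere dense in $\RR$ for every $d$. Then Conjecture \ref{conj-term} holds in all dimensions.
\end{thm}

In particular, termination for log canonical pairs with real boundary follows from the ACC for the sets $\mathcal{M}_d$. It also follows if all accumulation points of these sets are rational. In Section \ref{sec-index} we deduce from the same construction that \emph{Conjecture \ref{conj-index}, for integers $a$ only, implies Conjecture \ref{conj-term}} (Theorem \ref{main-index}).

These theorems are reductions: we do not prove Conjecture \ref{conj-term} itself. Their hypotheses are needed in all dimensions, because the dimension of the singularities we construct depends on the given sequence of flips.

The proof has two parts. First we show that, in an infinite sequence of flips, only finitely many divisors come close to computing the minimal log discrepancies along the flipping loci (Lemma \ref{lem-isolation}). For this we run Shokurov's count of algebraic cycles \cite{S} on local finite covers, and use discreteness in the manner of Nakamura \cite{N}. The closest earlier result that we know is due to Han and Liu \cite{HL}. They reduce termination to that of terminal flips and to the ACC for pairs with exactly one exceptional divisor of log discrepancy at most $1$. In the second part we turn the isolation of these divisors into many values of minimal log discrepancies (Proposition \ref{prop-progression}). We replace the boundary by a family of Calabi--Yau hypersurfaces and take finite quotients, whose discrepancies are computed as in the Reid--Tai criterion \cite{R}. We rely on the preprint \cite{L}, but not on \cite{O} or \cite{H}.

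\begin{note}\label{notation}
A \emph{valuation} on $X$ is $v=c\cdot\ord_E$, where $c\in\QQ_{>0}$ and $E$ is a prime divisor over $X$. It is \emph{integral} if $c\in\ZZ$. We put $a(v,X,\Delta)=c\cdot a(E,X,\Delta)$. For a $\QQ$-Cartier divisor $D$ we define $v(D)\in\QQ$ by means of a local equation of a multiple of $D$. Valuations are extended and restricted without rescaling. With this convention, log discrepancies are unchanged by finite covers which are \'etale in codimension one (see the proof of \cite[Proposition 5.20]{KM}). For $x\in\RR/\ZZ$ we write $\langle x\rangle$ for its representative in $(0,1]$.
\end{note}

\section{On minimal log discrepancies after Ambro and Landi}\label{sec-mld}

This section collects the results that we quote and two consequences of them. Let $(X,\Delta)$ be a klt pair with $\RR$-boundary.

\begin{defi}
For a nonempty closed subset $Z\subsetneq X$, let $\mld(Z;X,\Delta)$ be the minimum of $a(v,X,\Delta)$ over the integral valuations with center in $Z$. For a non-generic point $\eta\in X$, let $\mld(\eta;X,\Delta)$ be the minimum over those whose center is exactly $\overline{\{\eta\}}$. We omit $\Delta$ when it is zero.
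\end{defi}

\begin{thm}\label{thm-known}
The following hold.
\begin{enumerate}
\item (\cite[Section 2]{A}) If $V\subsetneq X$ is a subvariety with generic point $\eta_V$, then $\mld(x;X,\Delta)=\mld(\eta_V;X,\Delta)+\dim V$ for a general closed point $x\in V$. Minimal log discrepancies at closed points are additive under products.
\item (\cite{L}) The function $x\mapsto\mld(x;X,\Delta)$ is lower semicontinuous on the closed points of $X$. In particular it is at most $\dim X$.
\item (\cite[Theorem 5.6]{HLS}, cf.~\cite{N}) Let $n\in\ZZ_{>0}$ and $\delta\in(0,1)^s$. Then $\delta=\sum_l\lambda_l\delta^l$ for finitely many $\delta^l\in((0,1)\cap\QQ)^s$ and real $\lambda_l>0$ with $\sum\lambda_l=1$, with the following property. If $(X',\sum_j\delta_jD_j)$ is a log canonical pair of dimension $n$ and the $D_j$ are distinct prime divisors, then every $(X',\sum_j\delta^l_jD_j)$ is log canonical.
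\end{enumerate}
\end{thm}

\begin{rem}
It suffices to know (2) for $\QQ$-boundaries. Indeed, if we approximate the $\lambda_l$ in (3) by rational numbers, we obtain klt pairs with $\QQ$-boundary whose minimal log discrepancies converge uniformly to those of $(X,\Delta)$.
\end{rem}

The next lemma is well known.

\begin{lem}\label{lem-finite}
Only finitely many integral valuations $v$ with center in $Z$ satisfy $a(v,X,\Delta)<\mld(Z;X,\Delta)+1$.
\end{lem}

\begin{proof}
Take a log resolution $W\to X$ and a simple normal crossing divisor $\sum E_j$ containing the exceptional locus and the strict transform of $\Delta$, such that the preimage of $Z$ is a union of some $E_j$. Then
$$
a(v,X,\Delta)=a\Bigl(v,W,\sum E_j\Bigr)+\sum_j v(E_j)\,a(E_j,X,\Delta).
$$
The first term is a non-negative integer. The second is at least $\mld(Z;X,\Delta)$, since $v(E_j)\ge1$ for some $E_j$ over $Z$. So the first term vanishes, and $v$ is monomial at a stratum of $\sum E_j$. It is determined by that stratum and by the integers $v(E_j)$, which are bounded because $a(E_j,X,\Delta)>0$.
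\end{proof}

\begin{defi}\label{def-type}
Fix $\QQ$-Cartier Weil divisors $D_0,\dots,D_s$ on $X$, and put $H=\bigoplus_j\ZZ D_j$. The \emph{type} of an integral valuation $v$ is the homomorphism
$$
\theta(v):H\to\QQ/\ZZ,\qquad D\mapsto v(D)\bmod\ZZ .
$$
For $m\in\ZZ_{>0}$ and a non-generic point $\eta$, let $\mu^m(\eta)$ be the minimum of $a(v,X,\Delta)$ over the integral valuations with center $\overline{\{\eta\}}$ and $m\,\theta(v)=0$.
\end{defi}

\begin{lem}\label{lem-closed}
For $b\in\RR$, the closed points $x$ with $\mu^m(x)\le b$ form a closed subset $W$ of $X$. A subvariety $V\subsetneq X$ lies in $W$ if and only if $\mu^m(\eta_V)+\dim V\le b$.
\end{lem}

\begin{proof}
The question is local, so we may assume that $emD_j=\divi(g_j)$ for some $e\in\ZZ_{>0}$ and all $j$. Let $\pi:Y\to X$ be the normalization in the field obtained by adjoining all $g_j^{1/e}$. It is Galois and \'etale in codimension one. The value group of an extension of $v$ to $Y$ is generated by that of $v$ and by the numbers $v(g_j)/e=m\,v(D_j)$. Thus the extension is integral if and only if $v$ is integral and $m\,\theta(v)=0$. Hence $\mu^m(\pi(y))=\mld(y;Y,\pi^*\Delta)$ for every non-generic point $y$. Now apply Theorem \ref{thm-known} (1) and (2) to $Y$.
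\end{proof}

\section{Proof of Theorem \ref{main}}\label{sec-proof}

Suppose that Conjecture \ref{conj-term} fails. Then there is an infinite sequence of flips of projective $\QQ$-factorial klt pairs. This reduction is standard. If there were no such sequence, then flips of projective $\QQ$-factorial dlt pairs would terminate, by induction on the dimension and special termination \cite[Theorem 4.2.1]{F}. But a sequence of log canonical flips lifts to an MMP on a dlt blow-up (cf.~\cite[Remark 2.9]{B}).

So we fix an infinite sequence of flips
$$
(X_0,\Delta_0)\dashrightarrow(X_1,\Delta_1)\dashrightarrow(X_2,\Delta_2)\dashrightarrow\cdots
$$
of projective $\QQ$-factorial klt pairs of dimension $n$. Let $Z_i\subset X_i$ and $Z_i^+\subset X_{i+1}$ be the flipping and the flipped locus, and write $a_i(v)=a(v,X_i,\Delta_i)$. By \cite[Lemma 3.38]{KM} we have $a_{i+1}(v)\ge a_i(v)$. The inequality is strict if and only if $v$ has center in $Z_i$, or equivalently in $Z_i^+$. In this case we say that $v$ \emph{moves at step $i$}.

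Let $D_0$ be a canonical divisor and $D_1,\dots,D_s$ the components of $\Delta_0$. We use the same letters for their strict transforms. Let $\theta_i(v)$ be the type of $v$ on $X_i$. If $v$ does not move at step $i$, then $\theta_{i+1}(v)=\theta_i(v)$.

By Theorem \ref{thm-known} (3) we have $\Delta_i=\sum_l\lambda_l\Delta_i^l$, where each $(X_i,\Delta_i^l)$ is log canonical, and where the $\lambda_l$ and the rational coefficients of $\Delta_i^l$ do not depend on $i$. Fix an integer $p\ge3$ such that all $p\Delta_i^l$ are integral. If $v$ is integral and $m\,\theta_i(v)=0$, then $pm\cdot a(v,X_i,\Delta_i^l)$ is a non-negative integer. Hence
\begin{equation}\label{eq-discrete}
m\,\theta_i(v)=0\ \Longrightarrow\ a_i(v)\in\Lambda_m:=\Bigl\{\frac1{pm}\sum_l\lambda_ln_l\Bigm| n_l\in\ZZ_{\ge0}\Bigr\}.
\end{equation}
Every bounded subset of $\Lambda_m$ is finite. Finally, put
$$
\alpha_i=\mld(Z_i;X_i,\Delta_i),\qquad \alpha=\liminf_i\alpha_i .
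$$
We have $\alpha\le n$ by Theorem \ref{thm-known} (2).

\begin{lem}\label{lem-isolation}
There exist $\gamma>0$, a finite set $\mathcal{S}$ of integral valuations, an element $w\in\mathcal{S}$, and an infinite set $\mathcal{I}$ of indices such that, for $i\in\mathcal{I}$:
\begin{enumerate}
\item every integral valuation $v$ with center in $Z_i$ and $a_i(v)<\alpha+\gamma$ belongs to $\mathcal{S}$,
\item $w$ has center in $Z_i$ and $a_i(w)=\alpha_i<\alpha$, and
\item the order $r_i$ of $\theta_i(w)$ tends to infinity with $i$.
\end{enumerate}
\end{lem}

\begin{proof}
All valuations in this proof are integral. After discarding finitely many flips, we may assume that $\alpha_i>\alpha-1/2$ for all $i\ge0$. Take $m$ such that all $mD_j$ are Cartier on $X_0$. We call $v$ \emph{regular on $X_i$} if $m\,\theta_i(v)=0$. Every valuation is regular on $X_0$, and it stays regular until it has moved.

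Choose $\gamma\in(0,1/2)$ with
\begin{equation}\label{eq-gamma}
\Lambda_m\cap(\alpha-\gamma,\alpha+\gamma)\subset\{\alpha\},
\end{equation}
and choose $N$ with $\alpha_i>\alpha-\gamma$ for all $i\ge N$. A move of $v$ at step $i$ is called \emph{low} if $a_i(v)<\alpha+\gamma$. Since $\alpha+\gamma<\alpha_i+1$, each step has only finitely many low moves by Lemma \ref{lem-finite}.

\begin{cl}\label{cl-ineq}
For $i\gg0$ the following hold for every $v$ which moves at step $i$.
\begin{itemize}
\item[(a)] If $v$ is regular on $X_i$, then $a_i(v)\ge\alpha$.
\item[(b)] If $v$ is regular on $X_{i+1}$, then $a_{i+1}(v)>\alpha$.
\end{itemize}
\end{cl}

\begin{proof}[Proof of Claim \ref{cl-ineq}]
For $i\ge N$ we have $a_{i+1}(v)>a_i(v)>\alpha-\gamma$. By \eqref{eq-discrete} and \eqref{eq-gamma} this gives (a), and it gives $a_{i+1}(v)\ge\alpha$ in (b).

Suppose that $v$ moves at step $i$ and $a_{i+1}(v)=\alpha$. Let $j\le i$ be the first step at which $v$ moves. Then $v$ is regular on $X_j$ and $a_j(v)<\alpha$, so $j<N$ by (a). Thus $v$ is one of the finitely many valuations with a low move before step $N$. Each of them reaches the value $\alpha$ by a move at most once. So only finitely many $i$ are affected.
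\end{proof}

\begin{cl}\label{cl-cycles}
There are only finitely many $i$ such that a valuation which is regular on $X_i$ makes a low move at step $i$.
\end{cl}

\begin{proof}[Proof of Claim \ref{cl-cycles}]
We follow \cite{S}. Suppose that there are infinitely many such steps. For $i\ge N$, the valuation $v$ in question has $a_i(v)=\alpha$ by \eqref{eq-gamma}. Take $e$ such that its center has dimension $e$ for infinitely many $i$.

Let $W_i\subset X_i$ be the closed set $\{\mu^m\le\alpha+e\}$ of Lemma \ref{lem-closed}. The flip identifies $W_i\setminus Z_i$ with $W_{i+1}\setminus Z_i^+$. We call this set $U_i$. By Lemma \ref{lem-closed} and Claim \ref{cl-ineq} (b),
$$
\dim(W_{i+1}\cap Z_i^+)<e\qquad\text{for } i\gg0,
$$
which means that the intersection is empty if $e=0$. By Lemma \ref{lem-closed} again, $W_i\cap Z_i$ contains a subvariety of dimension $e$ for infinitely many $i$.

For an algebraic set $W$, let $A(W)$ be the subspace of the Borel--Moore homology $H^{BM}_{2e}(W,\QQ)$ spanned by the subvarieties of dimension $e$. It is finite-dimensional. The restrictions $A(W_i)\to A(U_i)$ and $A(W_{i+1})\to A(U_i)$ are surjective. The second is injective for $i\gg0$, because $W_{i+1}\setminus U_i$ has real dimension less than $2e$. The first has a nonzero kernel for infinitely many $i$, because a subvariety of the projective set $W_i$ has nonzero class. So $\dim A(W_i)$ is eventually non-increasing and drops infinitely often. This is impossible.
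\end{proof}

Let $\mathcal{S}$ be the set of valuations which make a low move. The first move of such a valuation is low, and the valuation is regular just before it. So $\mathcal{S}$ is finite by Claim \ref{cl-cycles}, and (1) holds for all $i$.

Choose a subsequence along which $\alpha_i\to\alpha$. For large $i$ in it, $\alpha_i$ is computed by an element of $\mathcal{S}$. Hence one $w\in\mathcal{S}$ computes $\alpha_i$ for all $i$ in an infinite subset $\mathcal{I}$ of this subsequence. Since $w$ moves at these steps, the numbers $a_i(w)$, $i\in\mathcal{I}$, increase strictly to $\alpha$. This gives (2). For each $r$, only finitely many of them lie in $\Lambda_r$. So (3) follows from \eqref{eq-discrete}.
\end{proof}

The next lemma is independent of the flips. It removes a rational boundary, and at the same time it adds to the log discrepancy a prescribed function of the type.

\begin{lem}\label{lem-quotient}
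Let $(X,B)$ be an affine klt pair of dimension $n$ such that $pB$ is integral, where $p\ge3$. Let $L_1,\dots,L_h$ be Weil divisors, let $b_1,\dots,b_h\in\ZZ$, and let $M\in\ZZ_{>0}$. Assume that $K_X$, $pB$ and all $L_j$ are torsion in the class group, and that $(L_j,b_j)=(0,1)$ for at least two indices $j$. Put
$$
F_\ell(v)=a(v,X,B)+\sum_{j=1}^h\Bigl\langle v(L_j)+\frac{\ell\, b_j}{M}\Bigr\rangle\qquad(1\le\ell\le M).
$$
Let $Z\subsetneq X$ be closed. Then there are a klt variety $Q$ of dimension $n+p-2+h$ and a closed subset $Z'\subsetneq Q$ with the following properties.
\begin{enumerate}
\item For every integral valuation $\nu$ on $Q$ with center in $Z'$, there are $\ell$ and an integral valuation $v$ on $X$ with center in $Z$ such that $a(\nu,Q)\ge F_\ell(v)$.
\item For every integral valuation $v$ on $X$ with center in $Z$, there is an integral valuation $\nu$ on $Q$ with center in $Z'$ such that $a(\nu,Q)=F_1(v)$. The dimension of its center is at most $n+p-2$, and it depends only on $X$, $B$, $p$ and $v$.
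\end{enumerate}
\end{lem}

\begin{proof}
By adjoining roots of rational functions we obtain a finite cover $\pi:Y\to X$, \'etale in codimension one and with abelian Galois group $G$, on which $K_X$, $pB$ and the $L_j$ become divisors of semi-invariant functions. Write $\pi^*(pB)=\divi(f)$ and $\pi^*L_j=\divi(y_j)$, and let $\chi_f$ and $\chi_j$ be the characters of $f$ and $y_j$. The function $f$ is regular. The variety $Y$ is klt, hence Cohen--Macaulay, and $\omega_Y$ has a generator $\Omega_Y$. Put
$$
V=\{z_1^p+\dots+z_{p-1}^p=f\}\subset Y\times\Aff^{p-1}.
$$
The morphism $V\to Y$ is flat with irreducible generic fiber. It is smooth outside $\{z=0\}$, which has codimension at least $p-1\ge2$ in $V$. So $V$ is a normal Gorenstein variety. The group
$$
\Gamma=\{(g,\zeta,\xi)\in G\times\CC^*\times\CC^*\mid \zeta^p=\chi_f(g),\ \xi^M=1\}
$$
acts on $V\times\Aff^h$ as follows. It acts on $Y$ through $g$, each $z_k$ has character $\zeta$, and the coordinate $x_j$ of $\Aff^h$ has character $\chi_j(g)\xi^{b_j}$.

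This action is free in codimension one. Indeed, an element with $\xi\ne1$ acts nontrivially on two of the $x_j$. If $g\ne1$, the fixed locus lies over that of $g$ in $Y$. The remaining nontrivial elements have fixed locus in $\{z=0\}$. We put $Q=(V\times\Aff^h)/\Gamma$, and we let $Z'$ be the image of $V_Z\times\{0\}$, where $V_Z$ is the preimage of $Z$. Log discrepancies on $Q$ can be computed on $V\times\Aff^h$.

For a rational top form $\omega$ and $\nu=c\cdot\ord_E$, put $\wt_\nu(\omega)=c(\ord_E\omega+1)$. This number is unchanged by finite field extensions. Adjoin an element $y$ with $y^p=f$, and put $u_k=z_k/y$. Then $\CC(V)(y)$ is the function field of $Y'\times U$, where $\CC(Y')=\CC(Y)(y)$ and $U\subset\mathbb{P}^{p-1}$ is the closure of $\{\sum u_k^p=1\}$. The hypersurface $U$ is smooth of degree $p$, so the residue $\Omega_U$ of $du/(\sum u_k^p-1)$ is a nowhere vanishing form on $U$. The generator of $\omega_{V\times\Aff^h}$ given by adjunction becomes
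$$
\Omega=y^{-1}\Omega_Y\wedge\Omega_U\wedge dx_1\wedge\dots\wedge dx_h .
$$

Let $\nu$ be a valuation with center on $V\times\Aff^h$, and extend it to $Y'\times U\times\Aff^h$. Suppose that its restriction $v$ to $\CC(X)$ is nontrivial. Its restriction to $\CC(Y')$ is then $v'=c\cdot\ord_E$, and we choose the model $Y'$ to be smooth with $E$ a smooth divisor on it. We have $\wt_{v'}(y^{-1}\Omega_Y)=a(v,X,B)$. Let $T$ be the simple normal crossing divisor on $Y'\times U\times\Aff^h$ formed by the preimage of $E$ and the divisors $\{x_j=0\}$. The center of $\nu$ on this variety exists, because $U$ is proper, and it dominates $E$. Therefore
\begin{equation}\label{eq-weight}
a(\nu,V\times\Aff^h)=\wt_\nu(\Omega)=a(\nu,Y'\times U\times\Aff^h,T)+a(v,X,B)+\sum_j\nu(x_j).
\end{equation}
The first term on the right is non-negative, so the sum is positive. If $\nu$ is trivial on $\CC(X)$, then its center meets the smooth locus of $V\times\Aff^h$. Hence $V\times\Aff^h$ and $Q$ are klt.

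We prove (1). Extend $\nu$ to $V\times\Aff^h$. Its restriction $v$ to $\CC(X)$ is integral with center in $Z$, and $\nu(x_j)>0$ for all $j$. Let $x$ be one of the coordinates with $(L_j,b_j)=(0,1)$, for which we take $y_j=1$. The functions $x^M$ and $x_j/(y_jx^{b_j})$ are $\Gamma$-invariant, so they have integral values. Thus $\nu(x)\equiv\ell/M$ for some $\ell$, and $\nu(x_j)\equiv v(L_j)+\ell b_j/M$ modulo $\ZZ$. Now \eqref{eq-weight} gives $a(\nu,Q)\ge F_\ell(v)$.

We prove (2). Extend $v$ to $v'=c\cdot\ord_E$ on $Y'$. Let $\nu$ be the monomial valuation at the generic point of $E\times U\times\{0\}$ with weight $c$ on $E$ and with $\nu(x_j)=\langle v(L_j)+b_j/M\rangle$. The first term on the right of \eqref{eq-weight} vanishes, so the log discrepancy is $F_1(v)$. Since $\nu(z_k)=v(B)\ge0$, the valuation has a center on $V\times\Aff^h$, and it lies in $V_Z\times\{0\}$. Let $C$ be the center of $v$ on $X$. The center of $\nu$ has dimension $\dim C$ if $v(B)>0$, and $\dim C+p-2$ if $v(B)=0$.

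It remains to check that $\nu$ is integral on $\CC(Q)$. The monomials $z^Ix^J$ with $I_1<p$ form a basis of $\CC(Y)[z,x]/(\sum z_k^p-f)$ over $\CC(Y)$, and the corresponding $u^I$ are linearly independent on $U$. Hence the value of $\sum\varphi_{I,J}z^Ix^J$ is the least value of its terms. If the sum is $\Gamma$-invariant, so is each term. Every element of $\CC(Q)$ is a quotient of two invariant sums, so it suffices to consider one invariant term $\varphi z^Ix^J$. Invariance means that
$$
|I|=pe\ \text{ for some } e\in\ZZ,\qquad \sum_jJ_jb_j\in M\ZZ,\qquad \psi:=\varphi f^e\prod_jy_j^{J_j}\in\CC(X).
$$
Thus $\nu(\varphi z^Ix^J)\equiv v(\psi)+\sum_jJ_jb_j/M\equiv0$ modulo $\ZZ$.
\end{proof}

We now combine the two lemmas.

\begin{prop}\label{prop-progression}
Suppose that Conjecture \ref{conj-term} fails. Then there exist positive integers $d$ and $q$, a number $\rho\ge6/q$, integers $r_i\to\infty$, and a convergent sequence of rational numbers $c_i$ with $qr_ic_i\in\ZZ$, such that
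$$
c_i+t\in\mathcal{M}_d\qquad\text{for all } t\in\tfrac1{r_i}\ZZ\cap(0,\rho).
$$
\end{prop}

\begin{proof}
We use the notation of Lemma \ref{lem-isolation}, and first make the boundary rational. Take positive rational numbers $\lambda'_l$ with $\sum\lambda'_l=1$ and $|\lambda'_l/\lambda_l-1|<\epsilon$. Put $B_i=\sum\lambda'_l\Delta_i^l$ and $a'_i(v)=a(v,X_i,B_i)$. Since the pairs $(X_i,\Delta_i^l)$ are log canonical,
$$
(1-\epsilon)a_i(v)\le a'_i(v)\le(1+\epsilon)a_i(v).
$$
We can therefore choose $\epsilon$, independently of $i\in\mathcal{I}$, so that $(X_i,B_i)$ is klt and every integral valuation $v$ with center in $Z_i$ satisfies
\begin{equation}\label{eq-gap}
a'_i(v)>a'_i(w)-\tfrac12,\qquad\text{and}\qquad a'_i(v)>a'_i(w)+\tfrac\gamma2\ \text{ if } v\notin\mathcal{S}.
\end{equation}
Replace $p$ by a multiple so that all $pB_i$ are integral. Fix an integer $M\ge\max\{6,4/\gamma\}$, and put
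$$
\rho=2/M,\qquad k=\#\mathcal{S},\qquad R=M+2k+4 .
$$

Fix $i\in\mathcal{I}$ and $t\in\frac1{r_i}\ZZ\cap(0,\rho)$. Let $X\subset X_i$ be an affine neighborhood of the generic point of the center of $w$, independent of $t$, on which all $D_j$ are torsion. Put $Z=Z_i\cap X$ and $B=B_i|_X$, and omit the index $i$ from $a'_i$ and $\theta_i$.

The image of $\theta(w)$ is $\frac1{r_i}\ZZ/\ZZ$. So there is $L\in H$ with $w(L)\equiv t$ modulo $\ZZ$. Every nonzero subgroup of $\QQ/\ZZ$ meets $[1/3,2/3]$. So for each $\sigma\in\mathcal{S}$ with $\theta(\sigma)\ne\theta(w)$ there is $L_\sigma\in H$ with
\begin{equation}\label{eq-separate}
\langle\sigma(L_\sigma)-w(L_\sigma)\rangle\in[1/3,2/3].
\end{equation}
Here types are computed on $X_i$. For the other $\sigma\in\mathcal{S}$ put $L_\sigma=0$. Choose integers $b_\sigma$ with $w(L_\sigma)-b_\sigma/M\in(0,\rho)$. We call the $k+1$ pairs $(L_\sigma,b_\sigma)$ and $(L,0)$ the \emph{tests}. A valuation $v$ \emph{passes} the test $(D,b)$ if $\langle v(D)-b/M\rangle<\rho$. Every valuation of type $\theta(w)$ passes all tests.

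Apply Lemma \ref{lem-quotient} to the following list of $h=R+2k+3$ pairs:
\begin{itemize}
\item $R$ copies of $(0,1)$;
\item the two pairs $(D,-b)$ and $(-D,b+2)$ for each test $(D,b)$;
\item one more copy of $(L,0)$.
\end{itemize}
We obtain a klt variety $Q$ whose dimension $d=n+p-2+h$ is independent of $i$ and $t$.

For $x\in\RR/\ZZ$, the sum $\langle x\rangle+\langle\rho-x\rangle$ equals $\rho$ if $\langle x\rangle<\rho$, and $1+\rho$ otherwise. Let $e(v)$ be the number of tests which $v$ fails. Then
$$
F_1(v)=c_*+a'(v)+e(v)+\langle v(L)\rangle,\qquad\text{where } c_*=(R+2k+2)/M.
$$
In particular $F_1(w)=c_*+a'(w)+t$. For $\ell\ge2$, the first inequality in \eqref{eq-gap} and the choice of $R$ give
$$
F_\ell(v)>a'(w)-\tfrac12+\tfrac{2R}M=a'(w)+c_*+\rho+\tfrac12>F_1(w).
$$
By Lemma \ref{lem-quotient}, $\mld(Z';Q)$ is therefore the minimum of $F_1(v)$ over the integral valuations with center in $Z$.

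Suppose that $F_1(v)\le F_1(w)$. Then $a'(v)+e(v)<a'(w)+\rho$. Since $\rho\le\min\{1/3,\gamma/2\}$, the inequalities \eqref{eq-gap} give $e(v)=0$ and $v\in\mathcal{S}$. Both $v$ and $w$ pass the test $(L_v,b_v)$, so $v(L_v)$ and $w(L_v)$ are at distance less than $1/3$ in $\RR/\ZZ$. By \eqref{eq-separate} we get $\theta(v)=\theta(w)$.

Let $w'$ minimize $a'$ among the integral valuations of type $\theta(w)$ with center in $Z$. We choose it independently of $t$. We have shown that
$$
\mld(Z';Q)=c_*+a'(w')+t,
$$
and that this value is attained by the valuation which Lemma \ref{lem-quotient} (2) attaches to $w'$. The dimension $\delta$ of its center is at most $n+p-2$ and does not depend on $t$. By Theorem \ref{thm-known} (1), the minimal log discrepancy of $Q$ at a general closed point of this center is
$$
c_i+t,\qquad\text{where } c_i=c_*+a'(w')+\delta .
$$

Since $r_i\,\theta(w')=0$, we have $pr_i\,a'(w')\in\ZZ$. So $q=pM$ satisfies $qr_ic_i\in\ZZ$ and $q\rho=2p\ge6$. Finally, $0<a'(w')\le a'(w)\le(1+\epsilon)\alpha$. Hence the $c_i$ are bounded, and we pass to a convergent subsequence.
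\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Suppose that Conjecture \ref{conj-term} fails, and let $c=\lim c_i$ in Proposition \ref{prop-progression}. Since $r_i\to\infty$, the closure of $\mathcal{M}_d$ contains the interval $[c,c+\rho]$. This contradicts the assumption.
\end{proof}

\section{Termination of flips under the index conjecture}\label{sec-index}

Proposition \ref{prop-progression} gives whole arithmetic progressions in $\mathcal{M}_d$, which is more than density. By taking products we can therefore hit one value exactly.

\begin{thm}\label{main-index}
Assume that Conjecture \ref{conj-index} holds for all $d$ and all positive integers $a$. Then Conjecture \ref{conj-term} holds in all dimensions.
\end{thm}

\begin{proof}
Suppose that Conjecture \ref{conj-term} fails. Take $d$, $q$, $\rho$, $r_i$ and $c_i\to c$ as in Proposition \ref{prop-progression}. Replacing $q$ by a multiple, we may assume that $q\ge2$. Let $a$ be an integer with $|a-q(c+\rho/2)|\le1/2$, and put $T_i=a-qc_i\in\frac1{r_i}\ZZ$. For $i\gg0$ we have
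$$
|T_i/q-\rho/2|<1/q\le\rho/6 .
$$
Write $T_i=t_1+\dots+t_q$ with $t_j\in\frac1{r_i}\ZZ$ and $|t_j-T_i/q|\le1/r_i$.

If two rational numbers differ by $1/r_i$, then the product of their denominators is at least $r_i$. So, after replacing $(t_1,t_2)$ by $(t_1+1/r_i,\,t_2-1/r_i)$ if necessary, the denominator of $c_i+t_1$ is at least $\sqrt{r_i}$. For $i\gg0$ all $t_j$ lie in $(0,\rho)$. Hence there are klt varieties $Q_j$ of dimension $d$ and closed points $x_j\in Q_j$ with $\mld(x_j;Q_j)=c_i+t_j$.

The product $P_i=Q_1\times\dots\times Q_q$ is klt of dimension $qd$. Its minimal log discrepancy at $x=(x_1,\dots,x_q)$ is $qc_i+T_i=a$. Suppose that $IK_{P_i}$ is Cartier at $x$. Then it is Cartier at $(x_1,x_2',\dots,x_q')$ for general $x'_j\in Q_j$. The minimal log discrepancy at this point is $c_i+t_1+(q-1)d$. Hence $I(c_i+t_1)\in\ZZ$, and so $I\ge\sqrt{r_i}$. The dimension $qd$ and the positive integer $a$ do not depend on $i$, while $r_i\to\infty$. This contradicts Conjecture \ref{conj-index}.
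\end{proof}

\begin{thebibliography}{HLS}

\bibitem[A]{A}
F.~Ambro, On minimal log discrepancies, Math. Res. Lett. \textbf{6} (1999), 573--580.

\bibitem[B]{B}
C.~Birkar, Existence of log canonical flips and a special LMMP, Publ. Math. Inst. Hautes \'Etudes Sci. \textbf{115} (2012), 325--368.

\bibitem[F]{F}
O.~Fujino, Special termination and reduction to pl flips, in \emph{Flips for 3-folds and 4-folds}, Oxford Univ. Press, 2007, 63--75.

\bibitem[G]{G}
Y.~Gongyo, Remarks on the non-vanishing conjecture, arXiv preprint (2012).

\bibitem[HL]{HL}
J.~Han and J.~Liu, On termination of flips and exceptionally noncanonical singularities, Geom. Topol. \textbf{29} (2025).

\bibitem[HLS]{HLS}
J.~Han, J.~Liu, and V.~V.~Shokurov, ACC for minimal log discrepancies of exceptional singularities, arXiv:1903.04338.

\bibitem[H]{H}
K.~Hashizume, Full termination of MMP for klt pairs with big boundaries, arXiv:2609.33679.

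\bibitem[K]{K}
M.~Kawakita, The index of a threefold canonical singularity, Amer. J. Math. \textbf{137} (2015), 271--280.

\bibitem[KM]{KM}
J.~Koll\'ar and S.~Mori, \emph{Birational geometry of algebraic varieties}, Cambridge Tracts in Math. \textbf{134}, 1998.

\bibitem[L]{L}
A.~Landi, Minimal log discrepancies are lower semicontinuous and bounded, arXiv:2611.30971.

\bibitem[N]{N}
Y.~Nakamura, On minimal log discrepancies on varieties with fixed Gorenstein index, Michigan Math. J. \textbf{65} (2016), 165--187.

\bibitem[NS]{NS}
Y.~Nakamura and K.~Shibata, A non-klt counterexample to Shokurov's index conjecture, arXiv:2608.28038.

\bibitem[O]{O}
OpenAI, Log abundance in characteristic zero, preprint, 24 September 2026.

\bibitem[R]{R}
M.~Reid, Young person's guide to canonical singularities, in \emph{Algebraic geometry, Bowdoin, 1985}, Proc. Sympos. Pure Math. \textbf{46}, Part 1, 1987, 345--414.

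\bibitem[S]{S}
V.~V.~Shokurov, Letters of a bi-rationalist V: Mld's and termination of log flips, Proc. Steklov Inst. Math. \textbf{246} (2004), 315--336.

\end{thebibliography}
\end{document}
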